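# Weyl sums on average along lines, and small values of polynomials modulo one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of integers $x\le P$ at which a real polynomial of degree $k$ lies within $\delta$ of an integer. Our bound has the shape of Weyl's inequality, with the optimal exponent $1/k$ in place of the exponents of order $k^{-2}$ given by Vinogradov's mean value theorem. It follows that Montgomery's conjectured estimate for Weyl sums holds on average over harmonics. For two-dimensional Weyl sums averaged over $P$ harmonics, we obtain a saving of order $1/k$ uniformly along almost every line, and show that this order is correct. We also pass from $k^{-2}$ to $1/k$ in three other problems: points on polynomial curves modulo an integer, the large sieve with power moduli, and integer points near a smooth curve.

## 1. Introduction

Let $k\ge2$ and $g(X)=\alpha_kX^k+\dots+\alpha_1X+\alpha_0\in\mathbb R[X]$, and consider the *Weyl sum*
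$$S(g)=\sum_{1\le x\le P}e(g(x)),\qquad e(z)=\exp(2\pi iz).$$
Suppose that
$$|\alpha_k-a/q|\le q^{-2},\qquad \gcd(a,q)=1. \tag{1.1}$$
The resolution of the main conjecture in Vinogradov's mean value theorem [6, 23] gives
$$S(g)\ll P^{1+\varepsilon}\big(q^{-1}+P^{-1}+qP^{-k}\big)^{1/(k(k-1))}, \tag{1.2}$$
whereas Montgomery [20, Chapter 3] conjectures that
$$S(g)\ll P^{1+\varepsilon}\big(q^{-1}+qP^{-k}\big)^{1/k}. \tag{1.3}$$

Exponents of order $k^{-2}$ also appear when Weyl sums are restricted to lines. For $\varphi\in\mathbb Z[X]$ of degree $k$, put
$$f(\alpha_1,\alpha_2)=\sum_{1\le x\le P}e\big(\alpha_1(\varphi(x)+x)+\alpha_2\varphi(x)\big). \tag{1.4}$$
Extending [7], Brandes and Shparlinski [8] proved that for almost all $\alpha_2$ the supremum of $|f|$ over $\alpha_1$ exceeds $P^{3/4-\varepsilon}$ infinitely often. The known upper bounds, such as those of [9], save only $P^{c_k}$ with $c_k\asymp k^{-2}$. In [8] this is identified as a limitation of arguments built on Vinogradov's theorem.

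Many applications of Weyl sums pass through the counting function
$$Z(g;P,\delta)=\#\{1\le x\le P:\ \|g(x)\|\le\delta\},$$
which involves only an average of $S(hg)$ over the harmonics $h\le1/\delta$. For large $k$, the available bounds for $Z$ again have exponents of order $k^{-2}$. The best of them is $2/(k(k+1))$, as in [16, 17]. We show that here the exponent in (1.3) can be reached.

**Theorem 1.** *Suppose that* (1.1) *holds and that $P^{-k}\le\delta\le1/2$. Then*
$$Z(g;P,\delta)\ll P^{1+\varepsilon}\Big(\delta+\frac1q+\frac{\delta q}{P^k}\Big)^{1/k}+P^{1/2+\varepsilon}.$$

Since $q^{-1}+qP^{-k}\ge P^{-k/2}$, it follows that for every $0<\delta\le1/2$ one has
$$Z(g;P,\delta)\ll P^{1+\varepsilon}\big(\delta+q^{-1}+qP^{-k}\big)^{1/k}.$$
The exponent $1/k$ cannot be increased. For $g=X^k/p^k$ one has $Z\ge\lfloor P/p\rfloor$, and for $g=X^k/q$ one has $Z\ge\min\{P,\lfloor(\delta q)^{1/k}\rfloor\}$. When $\delta$ exceeds about $P^{-1/k}$, the estimate (1.2) remains the better tool.

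Theorem 1 comes from an inverse theorem. Its conclusion resembles that of Baker's theorem on large Weyl sums [3] (see also [15]), which requires a sum of size $P^{1-O(1/k^2)}$.

**Theorem 2.** *Let $P$ be large in terms of $k$ and $\varepsilon$, and let $P^{-k}\le\delta\le1/2$. Suppose that $Z=Z(g;P,\delta)$ satisfies*
$$Z\ge P^{\varepsilon}\big(P\delta^{1/k}+P^{1/2}\big).$$
*Then there is a positive integer $r$ with*
$$r\le P^\varepsilon(P/Z)^k,\qquad \|r\alpha_j\|\le P^{\varepsilon}(P/Z)^k\,\delta P^{-j}\quad(0\le j\le k).$$

For Weyl sums we obtain the following.

**Theorem 3.** *Suppose that* (1.1) *holds and that $2\le H\le P^k$. Put*
$$\Theta=\Big(\frac1H+\frac1q+\frac{q}{HP^k}\Big)^{1/k}+P^{-1/2}.$$
*Then, for all complex numbers $c_x$,*
$$\frac1H\sum_{1\le h\le H}S(hg)\ll P^{1+\varepsilon}\Theta,\qquad 
\frac1H\sum_{1\le h\le H}\Big|\sum_{1\le x\le P}c_xe(hg(x))\Big|^2\ll P^{1+\varepsilon}\Theta\sum_{1\le x\le P}|c_x|^2 .$$

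Once $H\ge\min\{q,P^k/q\}$, the first estimate shows that the mean of $S(hg)$ satisfies the conjectured bound (1.3). The second applies to the Weyl sums along any progression $g_0+hg$, on taking $c_x=e(g_0(x))$.

To return to (1.4), put
$$\mathcal M(\alpha_2;P,H)=\sup_{\alpha_1\in\mathbb R}\Big(\frac1H\sum_{1\le h\le H}|f(h\alpha_1,h\alpha_2)|^2\Big)^{1/2}.$$

**Theorem 4.** *If $\alpha_2$ has irrationality exponent $2$, then*
$$\mathcal M(\alpha_2;P,H)\ll P^{1+\varepsilon}H^{-1/(2k)}\qquad(2\le H\le P).$$
*If $\varphi=X^k$ with $k\ge4$, then for almost all $\alpha_2$ there are arbitrarily large $P$ with*
$$\mathcal M(\alpha_2;P,P)\gg P^{1-2/(k+1)}.$$

The hypothesis of the first part holds for almost all $\alpha_2$, and for every algebraic irrational by Roth's theorem. Thus for $\varphi=X^k$ and $H=P$, the exponent saved along almost every line lies between $1/(2k)$ and $2/(k+1)$. The average over $h$ is essential to our argument, and we do not improve the bounds for an individual Weyl sum.

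We give three further applications. Kerr and Mohammadi [17], continuing [10], ask for the largest $\kappa_k$ such that a polynomial curve of degree $k$ modulo $m$ has $O(H^{1/k+\varepsilon})$ points in every square of side $H\le m^{\kappa_k}$. They prove that $\kappa_k\ge2/(k^2+1)$.

**Theorem 5.** *Let $\psi\in\mathbb Z[X]$ have degree $k$ and leading coefficient coprime to $m$, and let $2\le H\le m$. In any square of side $H$, the congruence $y\equiv\psi(x)\pmod m$ has*
$$\ll H^{1/k+\varepsilon}\big(1+Hm^{-1/k}\big)$$
*solutions.*

For $m=p^k$ and $\psi=X^k$ there are $\lfloor H/p\rfloor$ solutions with $1\le x\le H$ and $y=0$. Hence
$$1/k\le\kappa_k\le1/(k-1),$$
which answers the question asymptotically.

The large sieve with $k$th power moduli was introduced by Zhao [24]. The range in which its size is not known is $Q^k\le N\le Q^{2k}$.

**Theorem 6.** *For $Q^k\le N\le Q^{2k}$ and all complex numbers $c_n$,*
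$$\sum_{q\le Q}\ \sum_{\substack{1\le a\le q^k\\ \gcd(a,q)=1}}\Big|\sum_{M<n\le M+N}c_ne\Big(\frac{an}{q^k}\Big)\Big|^2\ll Q^{k+1+\varepsilon}\Big(\frac N{Q^k}\Big)^{1-1/k}\sum_{M<n\le M+N}|c_n|^2 .$$

Munsch [21] has the exponent $1-1/(k(k+1))$ in place of $1-1/k$. For $k\ge4$, Theorem 6 improves on [2, 4, 21] and on the other bounds surveyed in [4] throughout the interior of the range. For recent work on polynomial moduli, see [1].

Our last application is a $k$th derivative test for integer points near a curve.

**Theorem 7.** *Let $k\ge3$. Suppose that $\Phi\in C^k[0,P]$ is real and satisfies $\lambda\le|\Phi^{(k)}|\le A\lambda$, where $P^{-k}\le\lambda\le1$. For $0\le\delta\le1/2$, the number of integers $1\le x\le P$ with $\|\Phi(x)\|\le\delta$ is*
$$\ll P^{1+\varepsilon}\big(\lambda^{1/(3k-1)}+\delta^{1/k}\big)+(\delta/\lambda)^{1/k}.$$

The theorem of Huxley and Sargos [16] has $\lambda^{2/(k(k+1))}$ and $\delta^{2/(k(k-1))}$ in the first two terms. Konyagin [18] obtained exponents of order $1/k$ under an additional hypothesis on $\Phi^{(k+1)}$, and with further terms. The example $\Phi(x)=x^k/p^k$ shows that the exponent of $\lambda$ cannot exceed $1/k$.

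Our argument does not use Vinogradov's mean value theorem. On an interval of length about $\delta^{-1/k}$, Minkowski's theorem provides an irreducible integer polynomial $F(X,Y)$ which is small near the graph of $g$. This is Coppersmith's construction [11]. It was applied to real functions by Stehlé [22], and it is close to the determinant method of [5, 14]. The case of Theorem 2 that concerns roots of a congruence goes back to Konyagin and Steger [19].

The new step is to use the size of $F$, which removes any loss in the exponent. We enlarge the interval until $F$ ceases to be small, in the spirit of the major arcs in [16]. On most short pieces of the enlarged interval we then construct a second small polynomial coprime to $F$, and Bézout's theorem bounds the number of points.

**Notation.** We write $\|x\|$ for the distance from $x$ to the nearest integer. The parameters $P,H,N,Q$ are positive integers, $p$ is a prime, and $0<\varepsilon<1$ is arbitrary. Implied constants may depend on $k$ and $\varepsilon$, and on $\varphi$ and $\alpha_2$ in Theorem 4 and $A$ in Theorem 7. They never depend on $g$.

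## 2. Gathering the tools

### 2.1. Small polynomials

In §2.1 and §2.2, $g$ is any real polynomial of degree at most $k$, and $P^{-k}\le\delta\le1$. Put
$$\mathcal Z=\{(x,y)\in\mathbb Z^2:\ |y-g(x)|\le\delta\}.$$
Each $x$ occurs in at most three points of $\mathcal Z$.

Give $X^iY^j$ the weight $i+kj$. The weight of a polynomial is the largest weight of its monomials, so weights add under multiplication. Let $\mathcal V_D$ be the space of real polynomials of weight at most $D$, with the monomials as an orthonormal basis. Let $n_D$ be its dimension and $\Lambda_D$ its lattice of integer polynomials. We call a polynomial *irreducible* if it is non-constant and irreducible in $\mathbb Z[X,Y]$. Such a polynomial is primitive.

For $z\in\mathbb R$ and $r\ge1$, define
$$M_{z,r}(F)=\max\{|F(x,g(x)+v)|:\ x,v\in\mathbb C,\ |x-z|\le r,\ |v|\le\delta\}.$$
If $F\in\mathbb Z[X,Y]$ and $M_{z,r}(F)<1$, then $F$ vanishes at all points of $\mathcal Z$ with $|x-z|\le r$.

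The substitution
$$TF(X,Y)=F\big(z+rX,\ g(z+rX)+\delta Y\big)$$
preserves products and maps $\mathcal V_D$ onto itself. Since $M_{z,r}(F)$ is the maximum of $|TF|$ on the unit bidisc, it is comparable to the Euclidean norm of $TF$. By compactness,
$$M_{z,r}(FG)\asymp M_{z,r}(F)M_{z,r}(G). \tag{2.1}$$
In both statements the constants depend only on $k$ and the weights.

Order the monomials $X^iY^j$ first by $j$ and then by $i$. Then $T$ is triangular with diagonal entries $r^i\delta^j$. So $T\Lambda_D$ has covolume $r^{A_D}\delta^{B_D}$, where $A_D$ and $B_D$ are the sums of $i$ and of $j$ over the monomials of $\mathcal V_D$.

There are $d/k+O(1)$ monomials of weight exactly $d\ge1$. They contribute $d^2/(2k)+O(d)$ to $A_D$ and $d^2/(2k^2)+O(d)$ to $B_D$. Hence
$$A_D=\frac{D^3}{6k}+O(D^2),\qquad B_D=\frac{D^3}{6k^2}+O(D^2), \tag{2.2}$$
and for $1\le w\le D$,
$$\begin{gathered}A_D-A_{D-w}=\frac{wD^2}{2k}+O(w^2D),\qquad B_D-B_{D-w}=\frac{wD^2}{2k^2}+O(w^2D),\\ n_{D-w}=\frac{D^2}{2k}+O(wD).\end{gathered} \tag{2.3}$$
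These implied constants depend only on $k$.

**Lemma 1.** *Let $P$ be large, and let $1\le r\le P^{-\varepsilon}\delta^{-1/k}$. For every $z\in\mathbb R$ there is an irreducible $F$ of weight $O(1)$ with $M_{z,r}(F)\le1/2$.*

*Proof.* We have $1\le r\le P$ and $P^{-k}\le\delta\le1$. By (2.2), the covolume of $T\Lambda_D$ is therefore
$$(r\delta^{1/k})^{D^3/(6k)}P^{O(D^2)}\le P^{-\varepsilon D^3/(6k)+O(D^2)}.$$
Fix $D=D(k,\varepsilon)$ so that this is at most $P^{-1}$. Minkowski's theorem gives a non-zero $G\in\Lambda_D$ with $M_{z,r}(G)\ll P^{-1/n_D}$.

Write $G$ as a non-zero integer times at most $D$ irreducible polynomials. By (2.1), for large $P$ one of these factors has the required property. ∎

If the polynomial $F$ is not too small, there is a second one.

**Lemma 2.** *Let $F$ be irreducible of weight $w$. Suppose that $1\le r\le P$ and*
$$r\delta^{1/k}\le P^{-\varepsilon}M_{z,r}(F)^{1/w}. \tag{2.4}$$
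*Then $F$ vanishes at $O_w(1)$ points of $\mathcal Z$ with $|x-z|\le r$.*

*Proof.* We may assume that $P$ is large. Let $D>w$ and put $\mathcal W=T(F\mathcal V_{D-w})$, a proper subspace of $\mathcal V_D$. Since $F$ is primitive, Gauss's lemma gives
$$T\Lambda_D\cap\mathcal W=T(F\Lambda_{D-w}).$$

By (2.1), multiplication by $TF$ on $\mathcal V_{D-w}$ multiplies lengths by $\gg_D M_{z,r}(F)$. This intersection therefore has covolume
$$\gg_D M_{z,r}(F)^{n_{D-w}}\,r^{A_{D-w}}\delta^{B_{D-w}}$$
in $\mathcal W$. The orthogonal projection of $T\Lambda_D$ to $\mathcal W^\perp$ is a lattice, and its covolume is the quotient of the two covolumes. By (2.4) and (2.3), this quotient is
$$\ll_D r^{A_D-A_{D-w}}\,\delta^{B_D-B_{D-w}}\,\big(P^\varepsilon r\delta^{1/k}\big)^{-wn_{D-w}}\le P^{-\varepsilon wD^2/(2k)+O(w^2D)} .$$
Fix $D=D(k,\varepsilon,w)$ so that the last expression is at most $P^{-1}$.

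Apply Minkowski's theorem in $\mathcal W^\perp$. For large $P$ we obtain $G\in\Lambda_D$ not divisible by $F$, and a real polynomial $K$, such that
$$M_{z,r}(G-FK)<1.$$
At each point being counted, $F$ vanishes, so the integer $G(x,y)$ has modulus less than $1$. Thus $G$ vanishes there too. As $F$ is irreducible, $F$ and $G$ are coprime, and by Bézout's theorem they have at most $wD$ common zeros. ∎

### 2.2. Counting points near the graph

**Lemma 3.** *Let $F$ be irreducible of weight $w$, and let $1\le R\le2P$. The number of points of $\mathcal Z$ with $|x-z|\le R$ at which $F$ vanishes is*
$$\ll_w P^{2\varepsilon}\big(1+R\delta^{1/k}M_{z,R}(F)^{-1/w}\big).$$

*Proof.* Write $M=M_{z,R}(F)$ and $W=1+R\delta^{1/k}M^{-1/w}$. Let the maximum $M$ be attained at $(x^*,v)$. Put
$$\Psi(X)=F(X,g(X)+v),$$
a non-zero complex polynomial of degree at most $w$. Let $d(x)$ be the minimum of $R$ and the distances from $x$ to the roots of $\Psi$.

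For $|x-z|\le R$ and each root $\rho$, we have
$$\frac{|x-\rho|}{|x^*-\rho|}\ge\frac{|x-\rho|}{|x-\rho|+2R}\ge\frac{d(x)}{3R}.$$
Multiplying over the roots shows that, for real $x$ in this range and every $r\ge1$,
$$M_{x,r}(F)\ge|\Psi(x)|\ge M\Big(\frac{d(x)}{3R}\Big)^w. \tag{2.5}$$

Only $O_w(1)$ integers have $d(x)<1$. For $\Delta=1,2,4,\dots$ with $\Delta\le R$, let $E_\Delta$ be the set of integers with $|x-z|\le R$ and $\Delta\le d(x)<2\Delta$. This set is covered by $O_w(1)$ intervals of length $4\Delta$. Put
$$r=\frac{\Delta}{3P^\varepsilon W}\le P.$$

If $r<1$, then $\#E_\Delta\ll_w P^\varepsilon W$. Otherwise, (2.5) shows that every $x\in E_\Delta$ satisfies
$$r\delta^{1/k}\le P^{-\varepsilon}\frac{\Delta}{3R}M^{1/w}\le P^{-\varepsilon}M_{x,r}(F)^{1/w}.$$
We can cover $E_\Delta$ by $O_w(\Delta/r)=O_w(P^\varepsilon W)$ intervals of radius $r$ centred at points of $E_\Delta$. By Lemma 2, each contributes $O_w(1)$ points. Summing over the $O(\log P)$ values of $\Delta$ completes the proof. ∎

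All our theorems rest on the next result. We write $\mathcal Z_P$ for the set of points of $\mathcal Z$ with $|x|\le P$, and we put $M(F)=M_{0,P}(F)$.

**Proposition 4.** *At least one of the following holds.*

(i) *$\#\mathcal Z_P\ll P^{1+\varepsilon}\delta^{1/k}$.*

(ii) *There is an irreducible $F$ of weight $w\ll1$ with $M(F)\le1/2$. It vanishes on $\mathcal Z_P$, and*
$$\#\mathcal Z_P\ll P^{1+\varepsilon}\delta^{1/k}M(F)^{-1/w}.$$

*Proof.* It suffices to prove this with $3\varepsilon$ in place of $\varepsilon$. Put $r_0=P^{-\varepsilon}\delta^{-1/k}$, and note that $P\delta^{1/k}\ge1$. If $r_0<1$ or $P$ is bounded, then (i) is trivial.

Otherwise, for each integer $|z|\le P$, Lemma 1 gives an irreducible $F_z$ of bounded weight with $M_{z,r_0}(F_z)\le1/2$. If $M_{z,2P}(F_z)\le1/2$ for some $z$, then $M(F_z)\le1/2$, and (ii) follows from Lemma 3.

In the remaining case, continuity gives for each $z$ a radius $R_z\in[r_0,2P]$ with
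$$M_{z,R_z}(F_z)=1/2.$$
Then $F_z$ vanishes at every point of $\mathcal Z$ with $|x-z|\le R_z$. By Lemma 3, the number of these points is
$$\ll P^{2\varepsilon}(1+R_z\delta^{1/k})\ll P^{3\varepsilon}R_z\delta^{1/k}.$$

Choose a minimal subfamily of the intervals $[z-R_z,z+R_z]$ covering the integers in $[-P,P]$. If three intervals share a point, one of them lies in the union of the other two. So no point belongs to three of the chosen intervals, and their total length is $O(P)$. Summing over them gives (i). ∎

### 2.3. Two known estimates

**Lemma 5.** *Let $F$ be irreducible of degree $d$, and let $B_1,B_2\ge2$. Let $B$ be the maximum of $B_1^iB_2^j$ over the monomials $X^iY^j$ of $F$. The number of integer zeros of $F$ with $|x|\le B_1$ and $|y|\le B_2$ is*
$$\ll_d B^\varepsilon\exp\Big(\frac{\log B_1\log B_2}{\log B}\Big).$$

*Proof.* For absolutely irreducible $F$, this is Heath-Brown's extension [13, Theorem 15] of the theorem of Bombieri and Pila [5]. Otherwise every rational zero lies on two distinct conjugate components, so there are $O_d(1)$ of them. ∎

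**Lemma 6.** *Let $N\ge2$. Suppose that every interval of length $1/N$ modulo one contains at most $K$ of the real numbers $\theta_1,\dots,\theta_J$. With $n$ running over $N$ consecutive integers, we have*
$$\sum_j\Big|\sum_nc_ne(n\theta_j)\Big|^2\ll KN\sum_n|c_n|^2,\qquad \sum_n\Big|\sum_jc_je(n\theta_j)\Big|^2\ll KN\sum_j|c_j|^2 .$$

*Proof.* Split the $\theta_j$ into at most $3K$ sets, each $1/N$-spaced modulo one. The classical large sieve, applied to each set, gives the first bound. The second is its dual. ∎

## 3. Proofs of the main results

### 3.1. Proof of Theorem 2

We may assume that $0\le\alpha_j<1$ for all $j$. Then $y\ll P^k$ on $\mathcal Z_P$. Apply Proposition 4 with $\varepsilon'=\varepsilon/(2k)$. Since $\#\mathcal Z_P\ge Z$, alternative (i) is impossible for large $P$. Let $F$ be as in (ii).

By Cauchy's inequalities, the coefficients of $F(X,g(X)+V)$ are at most $\delta^{-w}$. Hence those of $F$ are at most $P^{O(1)}$.

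If $\deg_YF=0$, then $Z\ll1$. If $\deg_YF\ge2$, apply Lemma 5 with $B_1=P$ and $B_2\asymp P^k$. Here $B_2^2\le B\le P^{O(1)}$, so $Z\ll P^{1/2+\varepsilon'}$. Both conclusions contradict the hypothesis. Therefore
$$F=U(X)Y-V(X)$$
with coprime polynomials $U,V\in\mathbb Z[X]$.

Suppose that $U$ is not constant. The resultant of $U$ and $V$ is a non-zero integer of size $P^{O(1)}$. At each point of $\mathcal Z_P$ we have $U(x)\mid V(x)$, so $U(x)$ divides this resultant. The divisor bound gives $Z\ll P^{\varepsilon'}$, again a contradiction.

After changing the sign of $F$ if necessary, $U$ is therefore a positive integer $r$. Write $V=\sum_j b_jX^j$, and put $\alpha_j=0$ for $j>k$. Then
$$F(x,g(x)+v)=rv+\sum_j(r\alpha_j-b_j)x^j.$$
Cauchy's inequalities give
$$r\delta\le M(F),\qquad |r\alpha_j-b_j|P^j\le M(F)\le1/2. \tag{3.1}$$
In particular $b_j=0$ for $j>k$, so $w=k$. The bound in (ii) now reads
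$$M(F)\ll P^{\varepsilon/2}(P/Z)^k\delta.$$
Inserting this into (3.1) proves the theorem. ∎

### 3.2. Proof of Theorem 1

Put $\Xi=\delta+q^{-1}+\delta qP^{-k}$. Suppose that $P$ is large and that
$$Z\ge P^{1+\varepsilon}\Xi^{1/k}+P^{1/2+\varepsilon}.$$
Theorem 2 applies, and $P^\varepsilon(P/Z)^k\le P^{-\varepsilon}/\Xi$ because $k\ge2$. We obtain $r\ge1$ with
$$r\le P^{-\varepsilon}q<q/2,\qquad \|r\alpha_k\|\le P^{-\varepsilon}/q<1/(2q).$$
But $q\nmid ra$, so (1.1) gives $\|r\alpha_k\|\ge q^{-1}-rq^{-2}>1/(2q)$. This is a contradiction. ∎

### 3.3. Proof of Theorem 3

Put
$$K=\max_{\beta\in\mathbb R}Z(g-\beta;P,1/H). \tag{3.2}$$
Theorem 1 gives $K\ll P^{1+\varepsilon}\Theta$. The second estimate now follows from Lemma 6, applied to the points $g(x)$ with $N=H$.

For the first estimate, sort the values $g(x)$ into intervals of length $1/H$ modulo one. This gives
$$\sum_{h\le H}S(hg)\ll\sum_{x\le P}\min\{H,\|g(x)\|^{-1}\}\ll KH\log H,$$
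which suffices. ∎

### 3.4. Proof of Theorem 4

Write $\varphi=\sum_j u_jX^j$ and $g=(\alpha_1+\alpha_2)\varphi+\alpha_1X$, so that $f(h\alpha_1,h\alpha_2)=S(hg)$. Let $K$ be as in (3.2). By Lemma 6, the upper bound follows once we show that
$$K\le2P^{1+\varepsilon}H^{-1/k}$$
for large $P$, uniformly in $\alpha_1$.

Suppose that this fails. Since $H\le P$, Theorem 2 applies to some $g-\beta$ with $\delta=1/H$. Let $\gamma_k$ and $\gamma_1$ be the coefficients of $X^k$ and $X$ in $g$. We obtain $1\le r\le P^{1-\varepsilon}$ with
$$\|r\gamma_k\|,\ \|r\gamma_1\|\le P^{-1-\varepsilon}.$$
Now $u_k\alpha_2=(u_1+1)\gamma_k-u_k\gamma_1$, so $\|ru_k\alpha_2\|\ll P^{-1-\varepsilon}$. On the other hand, the hypothesis on $\alpha_2$ gives $\|ru_k\alpha_2\|\gg r^{-1-\varepsilon}\ge P^{-1}$. These bounds are incompatible for large $P$.

For the lower bound we use the theorem of Duffin and Schaeffer [12, Theorem I], as is done in [8], but with denominators $p^k$. That theorem applies to a function $\omega\ge0$ with $\sum\omega(q)=\infty$ which is supported on integers $q$ having at least $q/2$ reduced residues. It shows that for almost all $\alpha_2$, the inequality $|\alpha_2-a/q|<\omega(q)/q$ has infinitely many solutions.

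Take $\omega(p^k)=1/p$, and $\omega=0$ elsewhere. For almost all $\alpha_2$ we obtain infinitely many primes $p$ with
$$|\alpha_2-a/p^k|<p^{-k-1}$$
for some integer $a$. Put $\alpha_1=a/p^k-\alpha_2$ and $P=\lfloor p^{(k+1)/2}/10\rfloor$. Then $g(x)=ax^k/p^k+\alpha_1x$, and $\|g(x)\|\le1/(100P)$ for every multiple $x\le P$ of $p$.

The Fejér kernel $\sum_{|h|<P}(1-|h|/P)e(h\theta)$ is non-negative, and it is at least $P/2$ when $\|\theta\|\le1/(50P)$. Summing it over $\theta=g(x)-g(x')$ with $1\le x,x'\le P$ gives
$$P^2+2\sum_{1\le h\le P}|S(hg)|^2\ge\frac P2\Big\lfloor\frac Pp\Big\rfloor^2 .$$
For $k\ge4$ we have $P/p^2\to\infty$, so the term $P^2$ is negligible. Hence
$$\mathcal M(\alpha_2;P,P)\gg P/p\gg P^{1-2/(k+1)},$$
as required. ∎

## 4. Proofs of the applications

### 4.1. Proof of Theorem 5

After translating, we may assume that $1\le x,y\le H$. Apply Proposition 4 with
$$P=H,\qquad g=\psi/m,\qquad \delta=\max\{H/m,H^{-k}\}.$$
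Distinct solutions $(x,y)$ give distinct points $(x,(\psi(x)-y)/m)$ of $\mathcal Z_H$. So alternative (i) gives the required bound.

In case (ii), let $G$ be a primitive integer polynomial proportional to $F(X,(\psi(X)-Y)/m)$. It is irreducible, has bounded degree, and vanishes at every solution. If $\deg G\ge k$, then Lemma 5 with $B_1=B_2=H$ bounds the number of solutions by $O(H^{1/k+\varepsilon})$. It remains to exclude $\deg G<k$.

Since $F$ is primitive, there is a non-zero integer $c$ with
$$G(X,\psi(X)-mY)=cF(X,Y).$$
Suppose that a prime $p$ divides $c$.

- If $p\nmid m$, the substitution $Y\mapsto\psi(X)-mY$ is invertible modulo $p$. So $G\equiv0\pmod p$.
- If $p\mid m$, then $G(X,\psi(X))\equiv0\pmod p$. The polynomials $X^i\psi(X)^j$ with $i<k$ have distinct degrees modulo $p$. So again $G\equiv0\pmod p$.

As $G$ is primitive, we conclude that $c=\pm1$. Then
$$M(F)=\max\{|G(x,y)|:\ x,y\in\mathbb C,\ |x|\le H,\ |y|\le m\delta\}.$$
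Since $m\delta\ge1$ and $G$ is a non-zero integer polynomial, Cauchy's inequalities give $M(F)\ge1$. This contradicts (ii). ∎

### 4.2. Proof of Theorem 6

By Lemma 6, it suffices to show that for each real $\beta$ there are $O(Q^{2+\varepsilon}N^{-1/k})$ pairs of coprime integers $(q,a)$ with
$$1\le q\le Q,\qquad |a/q^k-\beta|\le1/N.$$
Apply Proposition 4 with $P=Q$, $g=\beta X^k$ and $\delta=Q^k/N$. Each such pair lies in $\mathcal Z_Q$, so alternative (i) gives the required bound.

In case (ii), let $F_w$ be the part of $F$ of weight exactly $w$. Then
$$F_w(x,y)=\int_0^1F\big(e(t)x,e(kt)y\big)e(-wt)\,dt.$$
The region $|x|\le Q$, $|y-\beta x^k|\le\delta$ in $\mathbb C^2$ is invariant under these rotations. Hence $M(F_w)\le1/2$, and $F_w$ also vanishes on $\mathcal Z_Q$.

Now $q^{-w}F_w(q,a)$ is a fixed non-zero polynomial in $a/q^k$ of bounded degree. So $a/q^k$ takes $O(1)$ values, and each value determines the coprime pair. This suffices because $N\le Q^{2k}$. ∎

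### 4.3. Proof of Theorem 7

Put
$$L=\lfloor\lambda^{-2/(3k-1)}\rfloor\le P,\qquad \eta=\delta+AL^{-(k-1)/2}.$$
We may assume that $L$ is large and that $\eta\le1/2$, since otherwise the result is trivial.

Cover $[0,P]$ by $O(P/L)$ subintervals $[u,u+L]$ with $u\in\mathbb Z$. Let $g_u$ be the Taylor polynomial of $\Phi(u+X)$ of degree $k-1$. On $[0,L]$ it approximates $\Phi(u+X)$ to within $A\lambda L^k\le AL^{-(k-1)/2}$. So $(u,u+L]$ contains at most $Z(g_u;L,\eta)$ of the integers being counted.

The intervals for which
$$Z(g_u;L,\eta)<L^\varepsilon\big(L\eta^{1/(k-1)}+L^{1/2}\big)$$
contribute $O\big(P^{1+\varepsilon}(\delta^{1/(k-1)}+L^{-1/2})\big)$ in total, which is acceptable. Call the other intervals exceptional.

On an exceptional interval, apply Theorem 2 in degree $k-1$. We obtain a positive integer $r\le L^{-\varepsilon}/\eta$ and a polynomial $V\in\mathbb Z[X]$ of degree less than $k$ such that
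$$E=r\Phi-V$$
is $O(L^{-\varepsilon})$ on $[u,u+L]$. In particular $|E|\le1/2$ there, $r\delta\le1/4$, and $r\le P^k$. After dividing by a common factor, we may assume that $rY-V(X)$ is primitive.

Let $J$ be the largest subinterval of $[0,P]$ containing $[u,u+L]$ on which $|E|\le1/2$. If $x\in J$ and $y$ are integers with $|\Phi(x)-y|\le\delta$, then $|ry-V(x)|<1$. Hence
$$ry=V(x),\qquad |E(x)|\le r\delta. \tag{4.1}$$

Since $E^{(k)}=r\Phi^{(k)}$ does not vanish, Rolle's theorem shows that the subset of $J$ where $|E|\le r\delta$ consists of $O(1)$ intervals. Let one of them have length $\ell>0$. Taking a $k$th difference across it gives
$$\lambda\ell^k\ll\delta. \tag{4.2}$$
If $J=[0,P]$, the total count is therefore $O(1+(\delta/\lambda)^{1/k})$, and we are done.

Otherwise $|E|=1/2$ at an endpoint of $J$. Interpolate $E$ at $k$ equally spaced points of the interval of length $\ell$. Using (4.2), we find that
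$$1\ll r\delta\big(|J|/\ell\big)^{k-1}+r\lambda|J|^k\ll r\delta\big(|J|/\ell\big)^k .$$
Thus $\ell r^{-1/k}\ll|J|\delta^{1/k}$.

Now apply Lemma 3 with $g=V/r$, with $F=rY-V(X)$, and with $1/r$ in place of $\delta$. Here $w=k$, and $M_{z,R}(F)=1$ for all $z$ and $R$. So an interval of length $\ell$ contains $O(P^{2\varepsilon}(1+\ell r^{-1/k}))$ integers satisfying the first condition in (4.1). It follows that $J$ contains
$$\ll P^{2\varepsilon}\big(1+|J|\delta^{1/k}\big)$$
of the integers being counted.

Finally, choose a minimal subfamily of the intervals $J$ that covers all the exceptional intervals. Its members have length at least $L$ and total length at most $2P$. They therefore contribute $O(P^{1+2\varepsilon}(L^{-1}+\delta^{1/k}))$, which completes the proof. ∎
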